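# The complete-graph profile for lattice trees and lattice animals on high-dimensional tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu and Slade computed the critical scaling profile of trees and connected subgraphs of the complete graph. They conjectured that the same profile governs lattice trees and lattice animals on the discrete torus in dimensions $d>8$. We prove this for both spread-out models, throughout the critical window. The susceptibility behaves exactly as conjectured. The conjectured formula for the two-point function holds on the whole plateau. It fails at the origin, and we prove a corrected form that holds uniformly on the torus. The only model-specific input is an up-to-constants estimate for the two-point function on $\mathbb Z^d$.

## 1. Introduction

### 1.1 The model

Let $\mathcal N=-\mathcal N\subset\mathbb Z^d\setminus\{0\}$ be a finite set containing the unit vectors. Join $x$ and $y$ by an edge when $y-x\in\mathcal N$. We write $|x|$ for the supremum norm, $\langle x\rangle=1+|x|$, $\Omega=\#\mathcal N$ and $L=\max_{x\in\mathcal N}|x|$. The *spread-out model* has $\mathcal N=\{x:0<|x|\le L\}$.

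A lattice animal is a finite connected subgraph, and a lattice tree is an acyclic lattice animal. Fix one of these two classes and call its members *polymers*. A polymer $A$ with $|A|$ edges has *weight* $z^{|A|}$. Let $z_c$ be the radius of convergence of $\sum_x\sum_{A\ni0,x}z^{|A|}$. For $t\ge0$ put
$$G_t(x)=\sum_{A\ni 0,x}(z_ce^{-t})^{|A|},\qquad \chi_t=\sum_xG_t(x),\qquad \xi=t^{-1/4}.$$
Thus $G_0$ is the critical two-point function.

For $r>2L$ let $\mathbb T=(\mathbb Z/r\mathbb Z)^d$, with the inherited edges, and let $V=r^d$. We identify $\mathbb T$ with $\Lambda=[-r/2,r/2)^d\cap\mathbb Z^d$ and write $\bar x\in\Lambda$ for the representative of $x\in\mathbb Z^d$. For $s\in\mathbb R$, summing over torus polymers, put
$$G^{\mathbb T}_s(a)=\sum_{A\ni0,a}\big(z_ce^{s/\sqrt V}\big)^{|A|},\qquad \chi^{\mathbb T}_s=\sum_{a\in\mathbb T}G^{\mathbb T}_s(a).$$

### 1.2 Previous results

On the complete graph with $V$ vertices and edge weight $(1+sV^{-1/2})/(eV)$, Liu and Slade [1] proved that the susceptibility is asymptotic to $V^{1/4}I(s)$ and the two-point function to $V^{-3/4}I(s)$, where
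$$I(s)=\frac e{\sqrt{2\pi}}\int_0^\infty y^{-1/2}e^{sy-y^2/2}\,dy .$$
They conjectured ([1, Conjecture 1.4], [2, Conjecture 1.5]) that for $d>8$ the same formulas hold for $\chi_s^{\mathbb T}$ and for $G_s^{\mathbb T}(a)-G_0(a)$, up to constant rescalings of $I$ and $s$.

The best torus results I know of are in [2]. For spread-out models with $d>8$, at $z=z_c-C_1V^{-1/2}$ with $C_1$ large, the susceptibility is of order $V^{1/4}$ and the two-point function is of order $\langle a\rangle^{2-d}+V^{-3/4}$. These estimates hold up to constants, and give no upper bound at or above $z_c$.

We use the following hypothesis.

**(H)** $d>8$, and there are $c,C,t_0>0$ such that for all $0<t\le t_0$ and all $x$,
$$c\,\langle x\rangle^{2-d}\,\mathbf 1\{|x|\le c\xi\}\ \le\ G_t(x)\ \le\ C\langle x\rangle^{2-d}e^{-c|x|/\xi}.$$

Hypothesis (H) is a theorem for spread-out trees and animals with $d>8$ and $L\ge L_0(d)$. The upper bound is [2, Theorems 1.1 and 1.2], together with $G_0(0)\le4$ from [3]. The lower bound is [2, Lemma 2.4]. (For trees, [7] gives a new proof of a slightly weaker upper bound.)

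### 1.3 New results

**Theorem 1.** Consider spread-out lattice trees or lattice animals with $d>8$ and $L\ge L_0(d)$, or more generally any model satisfying (H). There are constants $\alpha,\rho,\theta\in(0,\infty)$ such that, with
$$F(s)=e^{-1}\alpha^{-1/2}\theta^{-1/4}\,I\big(\rho\,\theta^{-1/2}s\big),$$
the following hold for every $s\in\mathbb R$ as $r\to\infty$.

(a) $\chi^{\mathbb T}_s\sim V^{1/4}F(s)$.

(b) If $a=a_r\in\Lambda$ and $|a|^{d-4}/\sqrt V\to\infty$, then $G^{\mathbb T}_s(a)-G_0(a)\sim V^{-3/4}F(s)$.

(c) Uniformly in $a\in\Lambda$, $\;G^{\mathbb T}_s(a)\sim G_0(a)+V^{-3/4}F(s)$.

(d) For $s'>s$, $\;G^{\mathbb T}_{s'}(0)-G^{\mathbb T}_s(0)\asymp V^{-1/4}$.

By monotonicity in $s$ and continuity of $F$, parts (a)–(c) also hold at $z=z_c+sV^{-1/2}$, with $F(s/z_c)$ in place of $F(s)$. So (a) is the conjecture for the susceptibility.

Part (b) is the conjecture for the two-point function, outside a region of radius about $r^{d/(2d-8)}=o(r)$. It covers the whole plateau, that is, all $a$ with $G_0(a)=O(V^{-3/4})$. By (d), the formula in (b) can hold at $a=0$ for at most one value of $s$. Some restriction on $a$ is therefore necessary, and (c) is the uniform statement.

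For nearest-neighbour models the theorem is conditional on (H). The case $d=8$ is not treated.

The proof also gives a result on $\mathbb Z^d$.

**Theorem 2.** Under (H), $\chi_t\sim(2\rho\alpha t)^{-1/2}$ as $t\downarrow0$.

For spread-out trees such a formula is due to Hara and Slade [4]. For animals, [2] records only bounds up to constants.

The constants are defined through an infinite random polymer $\mathcal I$ with law $\nu$, constructed in Section 3:
$$\rho=\tfrac12\,\nu(\deg_{\mathcal I}0),\qquad \theta=(\nu\otimes\nu)\Big(\frac1{\#(\mathcal I\cap\mathcal I')}\Big).\tag{1.1}$$
Here $\#$ counts vertices. The vertex factor $\alpha$ is defined in (4.2). As a consistency check, the complete-graph analogues are $\rho=\theta=1$ and $\alpha=e\cdot e^{-3}$, which give $F=I$.

### 1.4 Method and credit

A torus tree is a tree in $\mathbb Z^d$ with no two vertices congruent modulo $r$. For animals the same holds up to a negligible error. We show that congruent pairs come in clumps, and that the number of clumps is asymptotically Poisson with mean proportional to $|A|^2/V$. This produces the Gaussian factor in $I$. The two main ingredients are mixing (Section 3) and equidistribution modulo $r$ (Section 5). Both are derived from (H) alone.

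Several ideas are borrowed.

- Lifting polymers from the torus follows [2].
- Tree-graph bounds go back to [11], and their polymer version is used in [3].
- The factorisation of multi-point functions into lines and vertex factors was established for lattice trees in [6].
- For percolation, this factorisation was recently derived from mixing estimates in [9, 10]. Proposition 3.1 is an analogue of the "two-blob" estimate of [9].
- Lemma 3.2 adapts Hopf's argument from ergodic theory.
- Weighting a point by the inverse size of its clump is a standard device [12].

The corresponding torus problem for percolation was solved in [8].

## 2. Basic estimates

Assume (H) from now on. In Sections 2–7 we have $z=z_ce^{-t}$ with $t>0$ small, and we write $G=G_t$ and $\chi=\chi_t$. By (H), $\chi\asymp\xi^2$ and $G_0(x)\asymp\langle x\rangle^{2-d}$.

Implicit constants never depend on $t$, $r$ or spatial variables. Dependence on the cutoffs $R,M,K$ is displayed. Let $Q_R=\{x:|x|\le R\}$. "Disjoint" means vertex-disjoint.

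### A majorant

Let $H(x)=\langle x\rangle^{2-d}(1+|x|/\xi)^{-3}$, and let $H_j$ be its $j$-fold convolution. Then, for $n\ge1$,
$$G\lesssim H,\qquad H(y)\lesssim H(x)\ \text{ if }\langle y\rangle\gtrsim\langle x\rangle,\qquad \sum_{|x|\le n}H(x)\lesssim\min(n^2,\chi).\tag{2.1}$$
One of $|x|,|y|$ is at least $|x+y|/2$, so
$$H(x)H(y)\lesssim H(x+y)\,\big(H(x)+H(y)\big).\tag{2.2}$$
Summing (2.2), and using the standard convolution bound for powers [5, Proposition 1.7], we get
$$H_{j+1}\lesssim\chi H_j,\qquad H_j(x)\lesssim\langle x\rangle^{2j-d}\quad(j\le4).\tag{2.3}$$
If $|x|\ge r/8$, then $H(x)\lesssim V^{-1}\sum_{y\in x+\Lambda}H(y)$. Hence, for every residue class $a$ and all $r\le n\le\infty$,
$$\sum_{x\equiv a,\ r/8\le|x|\le n}H(x)\lesssim\frac{\min(n^2,\chi)}V.\tag{2.4}$$

### Splitting

Suppose that a polymer $A$ contains edge-disjoint connected subgraphs $P_1,\dots,P_j$, where single vertices are allowed. Assign the remaining edges one at a time to a part that they touch. This writes $A$ as an edge-disjoint union of polymers $A_i\supseteq P_i$, and these determine $A$.

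Consequently, the weight of the polymers containing edge-disjoint members of given families $\mathcal P_1,\dots,\mathcal P_j$ of connected subgraphs is at most the product, over $i$, of the weights of the polymers containing a member of $\mathcal P_i$. We call this *splitting*. It holds on any graph, and coefficientwise in $z$.

A *shape* $S$ is a tree with $m\ge2$ labelled leaves and all other vertices of degree three. There are $(2m-5)!!$ shapes, with $(-1)!!=1$. Each has $m-2$ internal vertices and $2m-3$ edges, which we call *lines*. An *embedding* $\mathbf x=(x_v)$ maps the vertices of $S$ to $\mathbb Z^d$ and sends the first leaf to $0$. A line $e$ then has a displacement $x_e$ and a length $|x_e|$. Put $H_S(\mathbf x)=\prod_eH(x_e)$.

Let $A$ have $m$ marked vertices, the first being $0$. In a spanning tree of $A$, take the subtree spanned by the marks. Allowing trivial paths, this subtree is a union of edge-disjoint paths arranged according to some $(S,\mathbf x)$. We call $(S,\mathbf x)$ a *skeleton* of the marked polymer.

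By splitting, the polymers with a given skeleton have weight $\lesssim H_S(\mathbf x)$. Since $|A|\le\frac\Omega2\#A$, we obtain in particular
$$\sum_{A\ni x,y,w}z^{|A|}\lesssim H(y-x)\big(H_2(w-x)+H_2(w-y)\big),\tag{2.5}$$
$$\sum_{A\ni0,x}|A|z^{|A|}\le\tfrac\Omega2\,\chi\,(G*G)(x),\qquad\sum_{A\ni0,x}|A|^2z^{|A|}\lesssim\chi^4H(x).\tag{2.6}$$

### Blocks

The *blocks* of a polymer are the components left after deleting all bridges. Two vertices of a block are joined by two edge-disjoint paths. For trees, blocks are single vertices.

**Lemma 2.1.** For $n\ge1$, the polymers containing $0$, $x$ and a block of $|\cdot|$-diameter greater than $n$ have weight $\lesssim\chi^4n^{-d}H(x)$.

*Proof.* Such a block is connected, so it contains $\gtrsim n^2$ pairs $v,v'$ with $|v-v'|\ge n/2$. For each pair take a closed trail through $v,v'$ and a path from $0$ to $x$. If the path meets the trail, keep its parts before the first and after the last meeting. Otherwise join it to the trail by a shortest path in $A$.

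In either case splitting gives a diagram with six lines, one cycle and four summed vertices. Some line of the cycle has length at least $n/8$, and we bound it by $Cn^{2-d}$. What remains is a tree with five lines, whose sum is $\lesssim\chi^4H(x)$ by (2.3). Finally divide by the number of pairs. ∎

We fix the intermediate scale
$$\ell=\xi^{(d+8)/(2d)},\qquad\text{so that}\qquad \ell^2=o(\chi),\quad\chi^4\ell^{-d}=o(1)\qquad(t\downarrow0).\tag{2.7}$$

## 3. Mixing

The *$R$-view* of a subgraph $A$ at $x$ is the restriction of $A-x$ to $Q_R$. A function is *local* if it depends only on some $R$-view at $0$. For local $f,g$ put
$$G^{f,g}(x)=\sum_{A\ni0,x}z^{|A|}f(A)\,g(A-x).$$
Write $\hat\varphi(\zeta)=\sum_x\varphi(x)e^{i\zeta\cdot x}$ for $\zeta\in[-\pi,\pi]^d$.

**Proposition 3.1.** There is a law $\nu$ on infinite connected subgraphs $\mathcal I\ni0$, with $\nu(y\in\mathcal I)\lesssim\langle y\rangle^{4-d}$, such that for all local $f,g$ and all $\varepsilon>0$, as $t\downarrow0$,
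$$\sup_\zeta\big|\hat G^{f,g}(\zeta)-\nu(f)\nu(g)\hat G(\zeta)\big|=o(\chi),\qquad\sup_{|\zeta|\ge\varepsilon}|\hat G(\zeta)|=o(\chi).$$

Since $d>8$, two independent copies of $\mathcal I$ have an intersection of finite mean size. Hence $\theta>0$ in (1.1).

### 3.1 Words

A *letter* is a triple $b=(B,p,q)$, where $B\ni0$ is a polymer, $p$ lies in the block of $0$ in $B$, and $q-p\in\mathcal N$. Put $|b|=|B|+1$ and $q(b)=q$. By splitting,
$$\sum_bz_c^{|b|}\le z_c\Omega\sum_pG_0(p)^2<\infty.\tag{3.1}$$
Extend $|\cdot|$ and $q(\cdot)$ additively to finite words.

The $j$-th *body* and *link* of a word $b_1b_2\cdots$ are the polymer $B$ and the edge $(p,q)$ of $b_j$, translated by $q(b_1\cdots b_{j-1})$. A word is *proper* if its bodies are disjoint. For an infinite proper word $\omega$, let $\mathcal I(\omega)$ be the union of its bodies and links. For a finite word $w$, let $P_w$ be the set of infinite words $\omega$ such that $w\omega$ is proper.

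Call a probability measure $\nu$ on infinite proper words *conformal* if $\nu(y\in\mathcal I)\lesssim\langle y\rangle^{4-d}$ and
$$\nu(wE)=z_c^{|w|}\nu(E)\qquad\text{for all finite $w$ and all measurable }E\subset P_w.\tag{3.2}$$

**Lemma 3.2.** Let $\nu$ be conformal and let $\zeta\in[-\pi,\pi]^d$. Let $h$ be a bounded measurable function such that, for every finite word $w$,
$$h(w\omega)=e^{i\zeta\cdot q(w)}h(\omega)\qquad\text{for $\nu$-a.e. }\omega\in P_w.\tag{3.3}$$
Then $h$ is a.s. constant, and the constant is $0$ if $\zeta\ne0$.

*Proof.* **Step 1: a stationary measure.** A *chain* consists of disjoint polymers $(B_j)_{j\in\mathbb Z}$ and edges $(p_j,q_j)$ from $B_j$ to $B_{j+1}$, such that $q_{j-1}$ and $p_j$ lie in the same block of $B_j$.

Cutting at edge $j$ gives a triple $(\omega_j^-,e_j,\omega_j^+)$. Here $e_j=q_j-p_j$, the word $\omega^+_j$ is read forwards from $q_j$, and $\omega_j^-$ is read backwards from $p_j$. Each triple determines the chain up to translation.

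On chains modulo translation, let $\mu$ be the finite measure $\nu\otimes\text{counting}\otimes\nu$ in the coordinates $(\omega_0^-,e_0,\omega_0^+)$, restricted to the event that the two halves are disjoint.

Apply (3.2) to the first letter of $\omega_0^+$. For each choice of $e_0$, $e_1$ and the body $B_1$ with its two distinguished vertices, $\mu$ becomes
$$z_c^{|B_1|+1}\,\mathbf 1\{\text{all bodies are disjoint}\}\,\nu(d\omega_0^-)\,\nu(d\omega_1^+).$$
Had we defined $\mu$ by cutting at edge $1$, then (3.2) applied to the first letter of $\omega_1^-$ would give the same expression. So $\mu$ is invariant under the index shift.

**Step 2: $h$ is determined by the other half.** The operator $U\varphi=e^{i\zeta\cdot(q_1-q_0)}\,\varphi\circ\text{shift}$ is unitary on $L^2(\mu)$. By (3.3) it fixes $h(\omega_0^+)$.

The $\sigma$-fields $\mathcal G_n=\sigma(\omega_n^-,e_n)$, $n\ge0$, increase and generate the full $\sigma$-field. The operator $U$ maps $L^2(\mathcal G_n)$ onto $L^2(\mathcal G_{n+1})$. So the distance from $h(\omega_0^+)$ to $L^2(\mathcal G_n)$ does not depend on $n$. It also tends to $0$, so it vanishes. Hence there is a measurable $\tilde h$ with
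$$h(\omega_0^+)=\tilde h(\omega_0^-,e_0)\qquad\mu\text{-a.e.}\tag{3.4}$$

**Step 3: gluing.** Let $\omega,\omega',\omega''$ be independent with law $\nu$. Consider the operations of deleting finitely many initial letters and of prefixing a finite word. There are countably many of them, and by (3.2) preimages of null sets under them are null. So almost surely:

- (3.3) holds, for every $w$, at every tail of $\omega'$ that lies in $P_w$;
- (3.4) holds for every chain in which $\omega_0^-$ is a tail of $\omega$ and $\omega_0^+$ is a finite word followed by a tail of $\omega'$.

Suppose that $y+\mathcal I(\omega')$ is disjoint from $\mathcal I(\omega)$. Join the two graphs by a shortest lattice path. Cutting the union at the bridges that separate its two ends gives a chain. For any sufficiently large $n$, index this chain so that edge $0$ is the reversed $n$-th link of $\omega$. The two properties above give
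$$e^{i\zeta\cdot y}h(\omega')=e^{i\zeta\cdot q_0}h(\omega_0^+)=e^{i\zeta\cdot q_0}\tilde h(\omega_0^-,e_0).$$
The right side depends only on $\omega$ and $n$.

Fix $v\in\mathbb Z^d$ and apply the same argument to $y+v+\mathcal I(\omega'')$. We get $h(\omega')=e^{i\zeta\cdot v}h(\omega'')$ almost surely on the event that both translates avoid $\mathcal I(\omega)$. The probability of this event tends to $1$ as $|y|\to\infty$, because $\sum_x\langle x\rangle^{4-d}\langle x-y\rangle^{4-d}\to0$. So the identity holds almost surely, for every $v$. The lemma follows. ∎

### 3.2 Proof of Proposition 3.1

Let $\mathbb P_t$ give mass $z^{|A|}/\chi$ to each pair $(A,x)$ with $0,x\in A$. Call a bridge *pivotal* if it separates $0$ from $x$.

If there are at least $n$ pivotal edges, cut at the first $n$ of them. This gives a proper word $w$ with $n$ letters and a remainder $q(w)+(A',x')$. The pair $(A',x')$ is arbitrary, except that $q(w)+A'$ must avoid the bodies of $w$. Thus, for proper $w$,
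$$\mathbb P_t(\text{begins with }ww')=z^{|w|}\,\mathbb P_t\big(\text{begins with }w',\ q(w)+A\text{ avoids the bodies of }w\big).\tag{3.5}$$

In particular $\mathbb P_t(\text{begins with }w)\le z_c^{|w|}$. By (3.1), the law of the first $n$ letters is tight. The bound in (3.1) also shows that the probability of fewer than $n$ pivotal edges is at most $C_n/\chi$, which tends to $0$.

By splitting, $\mathbb P_t(y\in A)\le(G_0*G_0)(y)\lesssim\langle y\rangle^{4-d}$. In the same way,
$$\mathbb P_t(y\text{ lies in the remainder after $n$ letters})\le\sum_vG_0^{\ge n}(v)\,G_0(y-v),$$
where $G_0^{\ge n}$ counts only polymers with at least $n$ edges. The right side tends to $0$ as $n\to\infty$, by dominated convergence. So local functions of $A$ are approximated by functions of finitely many letters, uniformly as $t\downarrow0$.

Take any sequences $t_j\downarrow0$ and $\zeta_j\to\zeta$, and a local $g$ with $|g|\le1$. Along a subsequence, $\mathbb P_{t_j}$ and the complex measures $e^{i\zeta_j\cdot x}g(A-x)\mathbb P_{t_j}$ converge on all events "begins with $w$". The limits are a probability measure $\nu$ on infinite proper words and a measure $h\nu$ with $|h|\le1$. By the previous paragraph, the convergence persists after multiplication by a local function of $A$.

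Letting $j\to\infty$ in (3.5) shows that $\nu$ is conformal. For fixed $w$ we have $g(A-x)=g(A'-x')$ unless $x'$ lies in a fixed finite set, and this has probability $O(1/\chi)$. So the same decomposition gives
$$(h\nu)(wE)=z_c^{|w|}e^{i\zeta\cdot q(w)}(h\nu)(E)\qquad(E\subset P_w),$$
which is (3.3). By Lemma 3.2, $h$ is constant, and $h=0$ if $\zeta\neq0$.

There is only one conformal measure. Indeed, if $\nu,\nu'$ are conformal, so is $\bar\nu=(\nu+\nu')/2$. The density $d\nu/d\bar\nu$ satisfies (3.3) with $\zeta=0$, so it equals $1$. We also write $\nu$ for the law of $\mathcal I(\omega)$.

Along the subsequence, $\hat G^{f,g}(\zeta_j)/\chi\to h\,\nu(f)$ and $\hat G^{1,g}(\zeta_j)/\chi\to h$. The sequences were arbitrary, so $\hat G^{f,g}=\nu(f)\hat G^{1,g}+o(\chi)$ uniformly in $\zeta$. Since $G^{1,g}(x)=G^{g,1}(-x)$, a second application gives the first claim. The second claim follows by taking $g=1$ and $\zeta\ne0$. ∎

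## 4. Factorisation

A *junction* $J=(B,(p_i,q_i)_{i=1}^3)$ consists of a polymer $B$, called its body, vertices $p_1=0,p_2,p_3$ in one block of $B$, and three edges $(p_i,q_i)$, called its links. Put $|J|=|B|+3$.

In $B$, take a closed trail through $0$ and $p_2$. Take two edge-disjoint paths from $p_3$ to $0$, and stop each when it first meets the trail. Splitting gives
$$\sum_Jz_c^{|J|}\lesssim G_0^{*4}(0)\,\sup_xG_0^{*2}(x)<\infty.\tag{4.1}$$
Define
$$\alpha=\sum_Jz_c^{|J|}\;\nu^{\otimes3}\big(B,\ q_1+\mathcal I_1,\ q_2+\mathcal I_2,\ q_3+\mathcal I_3\text{ are pairwise disjoint}\big).\tag{4.2}$$
Let $\alpha_R$ be the same sum restricted to $|J|\le R$, with disjointness required only inside $Q_{2LR}$. By (4.1), $\alpha_R\to\alpha$.

For each shape, fix an ordering of the three lines at each internal vertex. An *assembly* over $(S,\mathbf x)$ consists of:

- a junction $J_v$, translated by $x_v$, for each internal vertex $v$;
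- a polymer $A_e$, called a *piece*, for each line $e$, containing the two terminals of $e$.

The terminal of $e$ at a leaf $v$ is $x_v$. If $e$ is the $i$-th line at an internal vertex $v$, its terminal there is $x_v+q_i(J_v)$. The weight of the assembly is $\prod_vz^{|J_v|}\prod_ez^{|A_e|}$.

An assembly is *proper* if all pieces and bodies are pairwise disjoint. Their union with the links is then a polymer of the same weight, marked at the leaves. An assembly is *regular* if every line has length at least $\ell$ and $|q_i(J_v)|\le\ell/4$ for all $i,v$.

**Lemma 4.1.** Distinct proper assemblies give distinct marked polymers. For small $t$, a marked polymer that does not come from a regular proper assembly has a skeleton with a line shorter than $2\ell$, or has a block of diameter greater than $\ell/8$.

*Proof.* Contract every block of the marked polymer to a point. Let $\mathcal B$ be the subtree of the resulting tree spanned by the marks.

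For a proper assembly, $\mathcal B$ is a subdivision of $S$, and the links are the edges of $\mathcal B$ at its branch points. Deleting them recovers the bodies and pieces. This proves the first claim.

For the second claim, let $T$ be the subtree defining a skeleton $(S,\mathbf x)$. Assume that all lines have length at least $2\ell$ and all blocks have diameter at most $\ell/8$.

A path that leaves a block cannot return to it, so $T$ meets each block in a connected set. Contracting these sets gives $\mathcal B$. No block contains a whole line, and no line is covered by two adjacent blocks. Hence $\mathcal B$ is a subdivision of $S$ with no two branch points adjacent.

Cutting the three bridges at each branch point gives a proper assembly. Its embedding is within $\ell/8$ of $\mathbf x$ at each vertex, and $|q_i(J_v)|\le\ell/8+L$. So it is regular once $\ell\ge8L$. ∎

Fix $S$ and a function $\Phi$ of the $R_0$-views at the $m$ leaves. Let $W(\mathbf x)$ be the sum of weight times $\Phi$ over the regular proper assemblies over $(S,\mathbf x)$.

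Let $W^R(\mathbf x)$ be the corresponding sum over all assemblies over $(S,\mathbf x)$ such that, at each internal vertex $v$:

- $|J_v|\le R$;
- the body and the three incident pieces are pairwise disjoint inside $x_v+Q_{2LR}$.

In $W^R$, the function $\Phi$ is evaluated on the views of the leaf pieces.

The conditions in $W^R$ involve each piece only through its views at its terminals. Hence
$$W^R(\mathbf x)=\sum_{\mathbf J,\boldsymbol\eta}z^{\sum_v|J_v|}\,\Psi(\mathbf J,\boldsymbol\eta)\prod_eG^{\eta_e,\eta'_e}\big(x_e+v_e(\mathbf J)\big).\tag{4.3}$$
This is a finite sum in which $\eta_e,\eta_e'$ are indicators of views. The index set, the coefficients $\Psi$ and the shifts $v_e$ do not depend on $t$ or $\mathbf x$. In particular $|W^R|\le C_RH_S$. By the definition of $\alpha_R$,
$$\sum_{\mathbf J,\boldsymbol\eta}z_c^{\sum_v|J_v|}\,\Psi(\mathbf J,\boldsymbol\eta)\prod_e\nu(\eta_e)\nu(\eta_e')=\alpha_R^{m-2}\,\nu^{\otimes m}(\Phi).\tag{4.4}$$

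**Lemma 4.2.** There are numbers $\varepsilon_R\to0$ with the following property. Let $R\ge R_0$, $M>8LR$ and $\ell\ge4LR$. Suppose that all lines of $\mathbf x$ have length at least $\ell$, and that its vertices are at mutual distances greater than $M$. Then
$$|W(\mathbf x)-W^R(\mathbf x)|\le\big(\varepsilon_R+C_RM^{4-d}\big)H_S(\mathbf x).$$

*Proof.* All assemblies in both sums are regular. The terminals of a line $e$ are therefore at distance at least $|x_e|/2$. So for given junctions, the pieces have total weight $\lesssim H_S(\mathbf x)$. We discard three classes of regular assemblies, in turn.

1. Some $|J_v|>R$. By (4.1), the weight is at most $H_S(\mathbf x)$ times a quantity that tends to $0$ as $R\to\infty$.
2. Two pieces share a vertex outside all the boxes $x_v+Q_{2LR}$, $v\in S$. This vertex is at distance greater than $LR$ from all terminals. By (2.5) and Cauchy–Schwarz, the weight is $\lesssim H_S(\mathbf x)\sum_{|w|>LR}H_2(w)^2\lesssim R^{8-d}H_S(\mathbf x)$.
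3. A piece $A_e$ meets the box of a vertex not incident to $e$. By (2.5), the weight is at most $C_RM^{4-d}H_S(\mathbf x)$.

The boxes are disjoint, and each junction lies in its own box. In a remaining assembly, two pieces can therefore meet only in the box of a common internal vertex. So properness is equivalent to the local condition defining $W^R$. The two evaluations of $\Phi$ also agree, because only the leaf piece enters the box of a leaf. ∎

## 5. The susceptibility and equidistribution

Let $D^{f,g}=-\partial_tG^{f,g}$. The derivative inserts the factor $|A|=\sum_{y\in A}\frac12\deg_Ay$.

Take the shape with three leaves, placed at $0,x,y$, and let $\Phi=f\otimes g\otimes\frac12\deg$. Let $D^R(x)$ be the sum of $W^R$ over $y$ and over the position $p$ of the internal vertex. By (4.3), $D^R$ is a linear combination of finitely many fixed translates of convolutions $G^{f_1,g_1}*G^{f_2,g_2}$, with coefficients bounded by $C_R\chi$.

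**Lemma 5.1.** $\displaystyle\lim_{R\to\infty}\limsup_{t\downarrow0}\ \sup_x\frac{|D^{f,g}(x)-D^R(x)|}{\chi^2H(x)}=0.$

*Proof.* Polymers with a block of diameter greater than $\ell/8$ contribute $o(\chi^2)H(x)$. This follows from Cauchy–Schwarz, (2.6), Lemma 2.1 and (2.7).

Next consider $\sum_{p,y}H(p)H(x-p)H(y-p)$. The longer of the first two lines contributes a factor $\lesssim H(x)$. So the whole sum is $\lesssim\chi^2H(x)$, and the terms with a line shorter than $2\ell$ contribute $\lesssim\ell^2\chi H(x)=o(\chi^2)H(x)$. By (2.2) and (2.3), the terms in which two of $0,x,y$ are within distance $M$ contribute at most $C_M\chi H(x)$.

Apply Lemmas 4.1 and 4.2 to the remaining terms. Then let $t\downarrow0$, $M\to\infty$ and $R\to\infty$, in this order. ∎

**Proof of Theorem 2.** By Proposition 3.1, $(e^{i\zeta\cdot v}-1)\hat G(\zeta)=o(\chi)$ uniformly in $\zeta$, for each fixed $v$. So the shifts in (4.3) can be ignored in Fourier space. Proposition 3.1, (4.4) and Lemma 5.1 give
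$$-\partial_t\hat G(\zeta)=\rho\alpha\,\chi\,\hat G(\zeta)^2+o(\chi^3)\qquad\text{uniformly in }\zeta.\tag{5.1}$$
At $\zeta=0$ this says that $\partial_t(\chi^{-2})\to2\rho\alpha$. Since $\chi^{-2}\asymp t$, we get $\rho\alpha>0$ and $\chi^{-2}\sim2\rho\alpha t$. ∎

**Lemma 5.2.** $\hat G(\zeta)=o(\chi)$ as $|\zeta|\xi\to\infty$ with $\zeta\in[-\pi,\pi]^d$.

*Proof.* Let $\delta$ be the upper limit of $|\hat G(\zeta)|/\chi$ in this regime. By the lower bound in (H), the probability distribution $G/\chi$ dominates a fixed positive multiple of the uniform distribution on $Q_{c\xi}$. The Fourier transform of the latter is $O(1/(|\zeta|\xi))$. Hence $\delta<1$.

Fix $K>1$. For $\tau\in[t,Kt]$, (5.1) gives $|\partial_\tau\hat G_\tau(\zeta)|\le(\delta^2+o(1))|\partial_\tau\chi_\tau|$. Integrating,
$$|\hat G_t(\zeta)|\le\chi_{Kt}+(\delta^2+o(1))\chi_t .$$
So $\delta\le K^{-1/2}+\delta^2$ for every $K$. Since $\delta<1$, this forces $\delta=0$. ∎

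From here to the end of Section 7, let $r\to\infty$ with $t=\lambda/\sqrt V$ and $\lambda>0$ fixed. Then
$$\chi^4\asymp V,\qquad r\ll\ell\ll\xi.$$

**Proposition 5.3.** For local $f,g$, uniformly in $a\in\mathbb T$,
$$\sum_{x\equiv a,\ |x|\ge r}G^{f,g}(x)=\big(\nu(f)\nu(g)+o(1)\big)\frac\chi V.$$

*Proof.* The estimates below are uniform for $\lambda$ in compact subsets of $(0,\infty)$. Put
$$\varphi^\circ(a)=V\sum_{x\equiv a,\,|x|\ge r}\varphi(x).$$
On $\mathbb T$, we use the uniform probability measure to define norms, Fourier coefficients and the convolution $\star$. Let $[\varphi]_p$ be the $L^p$ distance from $\varphi^\circ$ to its mean.

Suppose that $|\varphi|,|\psi|\lesssim H$. By (2.4), $|\varphi^\circ|\lesssim\chi$. Moreover
$$(\varphi*\psi)^\circ=\varphi^\circ\star\psi^\circ+O(r^2\chi).\tag{5.2}$$
Indeed, both main terms are sums of $V\varphi(x)\psi(y)$ over pairs with $x+y\equiv a$, and they differ by two kinds of pairs.

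- Pairs with $|x+y|\ge r>\min(|x|,|y|)$. Here the larger norm is at least $r/2$, so (2.1) and (2.4) give $O(r^2\chi)$.
- Pairs with $|x+y|<r\le\min(|x|,|y|)$. Here $x+y$ takes at most $2^d$ values, which gives $O(V\chi r^{2-d})=O(r^2\chi)$.

By (2.3) and (2.4), translating $\varphi*\psi$ by a fixed vector also changes $[\varphi*\psi]_p$ by $O(r^2\chi)$. Note that $r^2\chi=o(\chi^2)$.

Now let $\varphi,\psi$ be functions of the form $G^{f,g}$. The Fourier coefficients of $\varphi^\circ$ are $\hat\varphi(\zeta)+O(r^2)$, for $\zeta\in\frac{2\pi}r\Lambda$. By Proposition 3.1 and Lemma 5.2, the mean is $(\nu(f)\nu(g)+o(1))\chi$ and the other coefficients are uniformly $o(\chi)$. By Parseval and (5.2), $[\varphi*\psi]_2=o(\chi^2)$.

Lemma 5.1 and (2.4) now give $[D^{f,g}]_2=o(\chi^3)$. For fixed $K>1$ we have
$$[G_t^{f,g}]_p\le C\chi_{Kt}+\int_t^{Kt}[D_\tau^{f,g}]_p\,d\tau,\tag{5.3}$$
with $C$ independent of $K$. Since $t\chi^3\asymp\chi$, letting $r\to\infty$ and then $K\to\infty$ gives $[G^{f,g}]_2=o(\chi)$ for all local $f,g$.

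We now repeat the argument in $L^\infty$. By Cauchy–Schwarz and (5.2),
$$[\varphi*\psi]_\infty\le[\varphi]_2[\psi]_2+o(\chi^2)=o(\chi^2).$$
So $[D^{f,g}]_\infty=o(\chi^3)$ by Lemma 5.1, and $[G^{f,g}]_\infty=o(\chi)$ by (5.3). ∎

## 6. Diagrams with congruent leaves

In Sections 6 and 7, $a=a_r\in\Lambda$ satisfies $|a|\to\infty$. Let $\mathcal U=r\mathbb Z^d\setminus\{0\}$.

Let $k\ge0$ and let $S$ have leaves $0,0',1,1',\dots,k,k'$. For an embedding put
$$u_0=x_{0'}-x_0-a,\qquad u_i=x_{i'}-x_i\quad(1\le i\le k).$$
We consider only embeddings with all $u_i\in r\mathbb Z^d$. A set $\mathcal X$ of such embeddings has *mass*
$$\|\mathcal X\|=\frac V\chi\sum_{\mathbf x\in\mathcal X}H_S(\mathbf x).$$
We use the following sets.

- $\mathcal X^*$ consists of the embeddings with $u_0,\dots,u_k\ne0$.
- $\mathcal X^{\ne}\subset\mathcal X^*$ requires in addition that $u_i\ne\pm u_j$ for $1\le i<j\le k$.
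- $\mathcal L(n)$ consists of the embeddings whose lines all have length at least $n$.

An embedding is *$M$-spread* if $|\overline{x_v-x_w}|>M$ for all pairs of distinct vertices other than the pairs $\{i,i'\}$, $1\le i\le k$.

**Lemma 6.1.** Let $r\le n=o(\xi)$, and fix $M$ and $K\ge1$.

(i) $\|\mathcal L(n)\|\lesssim1$. The elements of $\mathcal L(n)$ that are not in $\mathcal X^{\ne}$, or are not $M$-spread, have mass $o(1)$.

(ii) $\|\mathcal X^*\|\lesssim1$.

(iii) $\|\mathcal X^{\ne}\setminus\mathcal L(n)\|=o(1)$.

(iv) For $k=2$, $\ \limsup_r\|\{\mathbf x\in\mathcal X^*:u_1=u_2,\ |x_1-x_2|>K\}\|\lesssim K^{8-d}$.

*Proof.* For $k=0$, parts (i)–(iii) follow from (2.4) and $|a|\to\infty$. Let $k\ge1$.

(i) Choose one leaf from each of the $k+1$ pairs. The displacements of the $3k$ lines not ending at a chosen leaf are free of congruence conditions. Given these, the displacement of each chosen line is confined to one residue class. By (2.4), the mass is
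$$\lesssim\frac V\chi\,\chi^{3k}\Big(\frac\chi V\Big)^{k+1}\asymp1 .$$

A condition $u_j=0$ or $u_j=\pm u_i$ leaves at most two values for the $j$-th chosen displacement. This replaces one factor $\chi/V$ by $r^{2-d}=o(\chi/V)$.

If $v,w$ do not form one of the $k+1$ pairs, choose the leaves to be different from $v$ and $w$. The condition $|\overline{x_v-x_w}|\le M$ confines one free displacement to $C_M$ residue classes. This replaces one factor $\chi$ by $C_M\chi/V$. For the pair $\{0,0'\}$, we have $|\overline{x_{0'}-x_0}|=|a|>M$ for large $r$.

*Removing a pair.* For the other parts, let $S'$ be the shape spanned by the leaves other than $k,k'$, and let $\mathbf x'$ be the restriction of $\mathbf x$. The shape $S$ has four new vertices, and it subdivides one or two lines of $S'$.

From each subdivided line delete its longest part. This part has at least a third of the length of the line. Four new lines remain, and they form a forest that connects each new vertex to exactly one vertex of $S'$.

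There are at most four choices of the deleted lines, and we treat each separately. Given the choice and $\mathbf x'$, the displacements $w_1,\dots,w_4$ of the four remaining lines determine $\mathbf x$. By (2.1),
$$H_S(\mathbf x)\lesssim H_{S'}(\mathbf x')\prod_{j=1}^4H(w_j).$$
Let $v,v'$ be the vertices of $S'$ to which the forest connects $k,k'$ respectively. Then
$$u_k=x_{v'}-x_v+\sum_{j\in E}\pm w_j$$
for some $E\subset\{1,2,3,4\}$. We bound the sum of $\prod_jH(w_j)$ subject to $u_k\in\mathcal U$ in two cases.

*Case A: $|w_j|\ge r/8$ for some $j\in E$.* Sum first over $w_j$, which is confined to one residue class. By (2.4), the total is $\lesssim\chi^4/V\lesssim1$.

If some $|w_i|<n$ is also required, the bound improves to $n^2\chi^3/V=o(1)$. If the value of $u_k$ is prescribed, it improves to $\chi^3r^{2-d}=o(1)$.

*Case B: $|w_j|<r/8$ for all $j\in E$.* Then $|u_k-(x_{v'}-x_v)|<r/2$. Since $u_k\ne0$, we have $v\ne v'$. So the forest consists of two paths with two lines each, and $E=\{1,2,3,4\}$. The sum is at most
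$$H_4(\overline{x_v-x_{v'}})\lesssim\langle\overline{x_v-x_{v'}}\rangle^{8-d}\le1.$$
If $\mathbf x'$ is $M$-spread, this is $\lesssim M^{8-d}$ unless $\{v,v'\}=\{i,i'\}$ for some $1\le i<k$. In that exceptional case, $u_k=x_{v'}-x_v=\pm u_i$.

(ii) In both cases, adding a pair costs a bounded factor. So (ii) follows by induction on $k$.

(iii) By induction and (i), the $\mathbf x'$ that are not in $\mathcal L(3n)$ or are not $M$-spread have mass $o(1)$. Their extensions therefore also have mass $o(1)$.

For the other $\mathbf x'$, a line of $\mathbf x$ shorter than $n$ must be one of the $w_i$. Case A then contributes $o(1)$. Case B contributes $O(M^{8-d})$, because the exceptional case is excluded in $\mathcal X^{\ne}$. Let $M\to\infty$.

(iv) By (i) and (iii) for $k=1$, we may assume that $\mathbf x'$ is $M$-spread. Case A contributes $o(1)$, since $u_2$ is prescribed. Case B contributes $O(M^{8-d})$ unless $v=1$ and $v'=1'$. In that case $x_2-x_1=x_{2'}-x_{1'}$, and the sum is at most $\sum_{|w|>K}H_2(w)^2\lesssim K^{8-d}$. Let $M\to\infty$. ∎

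## 7. The Poisson limit

A *collision* of a polymer $A$ in $\mathbb Z^d$ is a pair $(y,u)$ with $u\in\mathcal U$ and $y,y+u\in A$. Let $Z_u$ be the number of collisions with vector $u$. Put
$$Z=\sum_{u\in\mathcal U}Z_u,\qquad X=\tfrac12\#\{u\in\mathcal U:Z_u>0\}.$$
Since $Z_u=Z_{-u}$, the number $X$ is an integer. Define
$$\mathsf E[Y]=\frac V\chi\sum_{x\in a+\mathcal U}\ \sum_{A\ni0,x}z^{|A|}\,Y(A),\qquad\kappa=\frac\theta{2\rho^2},\qquad\beta=(2\pi\rho\alpha)^{-1/2}.$$

**Proposition 7.1.** For every $k\ge0$, with $(X)_k=X(X-1)\cdots(X-k+1)$,
$$\mathsf E[(X)_k]\to(4k-1)!!\,\kappa^k(2\lambda)^{-2k}.$$

*Proof.* By splitting and Lemma 6.1(ii), $\mathsf E[Z^j]\lesssim1$ for every $j\geq 0$. Hence, for any event $\mathcal E$,
$$\mathsf E[Z^k\mathbf 1_{\mathcal E}]\lesssim\mathsf E[\mathbf 1_{\mathcal E}]^{1/2}.\tag{7.1}$$

We have the identity
$$2^k(X)_k=\sum\ \prod_{i=1}^k\frac1{Z_{u_i}},$$
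where the sum is over $k$-tuples of collisions $(y_i,u_i)$ with $u_i\ne\pm u_j$ for $i\neq j$. Let $Y_K$ be the same sum with $Z_{u_i}$ replaced by
$$\#\big((A-y_i)\cap(A-y_i-u_i)\cap Q_K\big).$$
Both sums are at most $Z^k$. They agree unless there are collisions $(y,u)$ and $(y',u)$ with $|y-y'|>K$. By Lemma 6.1(iv) and (7.1),
$$\lim_{K\to\infty}\limsup_{r\to\infty}\big|\mathsf E[2^k(X)_k]-\mathsf E[Y_K]\big|=0.\tag{7.2}$$

The quantity $\mathsf E[Y_K]$ is a sum over polymers marked at the $2k+2$ points $0,x,y_i,y_i+u_i$. Its summand is the weight times a function $\Phi$ of the views at the marks. We have $\nu^{\otimes(2k+2)}(\Phi)=\theta_K^k$, where
$$\theta_K=(\nu\otimes\nu)\big(1/\#(\mathcal I\cap\mathcal I'\cap Q_K)\big)\to\theta\qquad(K\to\infty).$$

Polymers with a block of diameter greater than $\ell/8$ contribute $o(1)$, by Lemma 2.1, (2.4), (2.7) and (7.1). Marked polymers having a skeleton with a line shorter than $2\ell$ contribute $o(1)$, by Lemma 6.1(iii). So Lemma 4.1 gives
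$$\mathsf E[Y_K]=\frac V\chi\sum_S\ \sum_{\mathbf x\in\mathcal X^{\ne}\cap\mathcal L(\ell)}W(\mathbf x)+o(1).$$

For $r>M$, the vertices of an $M$-spread element of $\mathcal X^{\ne}$ are at mutual distances greater than $M$ in $\mathbb Z^d$. By Lemma 4.2 and Lemma 6.1(i),
$$\mathsf E[Y_K]=\frac V\chi\sum_S\ \sum_{\mathbf x\in\mathcal L(\ell)}W^R(\mathbf x)+O\big(\varepsilon_R+C_RM^{4-d}\big)+o(1).$$

Insert (4.3), and sum first over the $k+1$ lines ending at primed leaves. Each of these ranges over one residue class. By Proposition 5.3, each gives $(\nu(\eta_e)\nu(\eta_e')+o(1))\chi/V$, uniformly in the other displacements. Here the fixed shift and the change of cutoff from $r$ to $\ell$ cost $O(\ell^2/V)=o(\chi/V)$, by (2.4).

Each of the other $3k$ lines then gives $(\nu(\eta_e)\nu(\eta_e')+o(1))\chi$, by Proposition 3.1 and (2.1). By (4.4) and Theorem 2, each of the $(4k-1)!!$ shapes contributes
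$$\Big(\frac{\chi^4}V\Big)^k\alpha_R^{2k}\theta_K^k+o(1)\ \longrightarrow\ \Big(\frac{\alpha_R^2\,\theta_K}{(2\rho\alpha\lambda)^2}\Big)^k .$$
Let $M$, $R$ and $K$ tend to infinity in this order, and use (7.2). ∎

Put
$$F_K(s)=\beta\int_0^Ky^{-1/2}e^{sy-\kappa y^2}\,dy.$$
A change of variables shows that $F_\infty$ is the function $F$ of Theorem 1.

**Corollary 7.2.** If $|a|\to\infty$, then for all $s\in\mathbb R$ and $0<K<\infty$,
$$V^{3/4}\sum_{x\in a+\mathcal U}\ \sum_{\substack{A\ni0,x:\ X(A)=0\\ |A|\le K\sqrt V}}\big(z_ce^{s/\sqrt V}\big)^{|A|}\ \longrightarrow\ F_K(s).$$

*Proof.* Consider the positive measures on $[0,\infty)$ given by
$$V^{3/4}\sum_{x\in a+\mathcal U}\sum_{A\ni0,x}z_c^{|A|}\,(X)_k\,\delta_{|A|/\sqrt V}.$$
Their Laplace transforms at $\lambda>0$ equal $V^{-1/4}\chi\,\mathsf E[(X)_k]$. By Theorem 2 and Proposition 7.1, these converge to
$$\beta\sqrt{\pi/\lambda}\,(4k-1)!!\,\kappa^k(2\lambda)^{-2k}=\beta\int_0^\infty y^{-1/2}(\kappa y^2)^ke^{-\lambda y}\,dy.$$
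By the continuity theorem for Laplace transforms [13, XIII.1], the mass of each interval $[0,K]$ converges to $\beta\int_0^Ky^{-1/2}(\kappa y^2)^k\,dy$.

The partial sums of $\sum_k(-1)^k(X)_k/k!$ bound $\mathbf 1\{X=0\}$ alternately from above and below. This proves the claim for $s=0$ and every $K$. Convergence of these distribution functions then gives the claim for every $s$. ∎

## 8. Proof of Theorem 1

Call a torus polymer *winding* if it contains a cycle whose lift to $\mathbb Z^d$ is not closed. Lifting is a bijection from the non-winding torus polymers containing $0$ to the polymers in $\mathbb Z^d$ that contain $0$ and have $X=0$.

For any $a\in\Lambda$, write
$$G_s^{\mathbb T}(a)=G_s^{(1)}(a)+G_s^{(2)}(a)+G_s^{(3)}(a).$$
The three terms count, respectively:

1. non-winding polymers whose lift contains $a$;
2. non-winding polymers whose lift contains a point of $a+\mathcal U$;
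3. winding polymers.

Put
$$\Gamma(a)=\langle a\rangle^{2-d}+V^{-3/4},\qquad\Delta(a)=V^{-1/4}\langle a\rangle^{4-d}+V^{-3/4}.$$
Since $r^2=o(V^{1/4})$, we have, with convolution on $\mathbb T$,
$$\sum_a\Gamma(a)\lesssim V^{1/4},\qquad\Gamma*\Gamma\lesssim V^{1/4}\Delta,\qquad\Delta\lesssim\Gamma.\tag{8.1}$$

### Step 1: bounds below the critical point

Take $s=-1$, which corresponds to $t=V^{-1/2}$. We claim that, uniformly in $a$,
$$G^{\mathbb T}_{-1}\lesssim\Gamma,\qquad G_{-1}^{(2)}\lesssim V^{-3/4},\qquad G_{-1}^{(3)}\lesssim V^{-1/4}\Delta,\tag{8.2}$$
$$0\le G_0(a)-G_{-1}^{(1)}(a)\lesssim V^{-1/4}\langle a\rangle^{4-d}+r^{2-d}.\tag{8.3}$$

Suppose that a torus polymer contains a trail from $0$ whose lift ends at $x$. Lift the trail. Then lift the other edges one at a time, each from an already lifted copy of one of its endpoints. The result is a polymer containing $0$ and $x$ whose edges project bijectively onto the original edges. So the torus polymers with such a trail have weight at most $G_t(x)$. Together with (2.4), this gives the first two bounds in (8.2).

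For the third bound, take a winding cycle and a path from $0$ to $a$.

- If they share at most one vertex, join them by a shortest path in the polymer. Splitting gives weight $\lesssim(\Gamma*\Gamma)(a)\,V^{1/4}\sum_{u\in\mathcal U}G_t(u)$.
- Otherwise, the first and last common vertices cut the cycle into two arcs with different lifted displacements. One of these has norm at least $r/2$. Splitting and (2.4) give weight $\lesssim V^{-3/4}(\Gamma*\Gamma*\Gamma)(a)$.

By (2.4) and (8.1), both expressions are $\lesssim V^{-1/4}\Delta(a)$.

To prove (8.3), first integrate (2.6) over $(0,t]$. This gives $G_0(a)-G_t(a)\lesssim V^{-1/4}\langle a\rangle^{4-d}$.

Next, $G_t(a)-G_{-1}^{(1)}(a)$ is the weight of the polymers containing $0$, $a$ and a collision. Put $P(w)=\sum_{u\in\mathcal U}H_2(w+u)$. The three shapes with four leaves bound this weight by a constant times
$$\chi H_2(a)P(0)+\sum_wH_2(a-w)H(w)P(w).$$
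For $w\in\Lambda$ we have $P(w)\lesssim\chi^2/V$, by (2.3) and (2.4). So the first term, and the terms with $w\in\Lambda$, total $\lesssim H_2(a)\chi^3/V\lesssim V^{-1/4}\langle a\rangle^{4-d}$.

For $w\notin\Lambda$ we have $H(w)\lesssim r^{2-d}$. So these terms total $\lesssim r^{2-d}\sum_{u\in\mathcal U}H_4(a+u)\lesssim r^{2-d}$. This proves (8.3).

### Step 2: proof of (a)

Let $c_n$ be $z_c^n$ times the number of pairs $(A,x)$ on the torus with $0,x\in A$ and $|A|=n$. Put
$$\mathfrak m_s=V^{-1/4}\sum_nc_n\,e^{sn/\sqrt V}\,\delta_{n/\sqrt V}.$$
This measure has total mass $V^{-1/4}\chi_s^{\mathbb T}$. We first show that, for each fixed $K$,
$$\mathfrak m_s[0,K]\to F_K(s).\tag{8.4}$$

For polymers with $|A|\le K\sqrt V$, the weights at $s$ and at $-1$ are comparable. By (8.2) and (8.3), types 1 and 3 contribute at most $C_Kr^2V^{-1/4}=o(1)$. The truncated type 2 term, multiplied by $V^{3/4}$, is bounded uniformly in $a$. By Corollary 7.2 it converges to $F_K(s)$ uniformly over $|a|\ge\sqrt r$. Averaging over $a$ gives (8.4).

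It remains to control large polymers. Splitting a polymer with three marks, coefficientwise in $z$, gives $nc_n\le\frac\Omega2(c*c*c)_n$. Equivalently,
$$y\,\mathfrak m_s(dy)\le\tfrac\Omega2\,\mathfrak m_s^{*3}(dy).$$

Let $N=F(s)+1$ and $K_0=8\Omega N^2$. By (8.4), $\mathfrak m_s[0,K_0]\le N$ for large $r$. For an atom $y>K_0$,
$$K_0\,\mathfrak m_s(K_0,y]\le\tfrac\Omega2\Big(\mathfrak m_s[0,y)^3+3\,\mathfrak m_s\{0\}^2\,\mathfrak m_s\{y\}\Big).$$
Since $\mathfrak m_s\{0\}\le1$ and $K_0\ge3\Omega$, the last term can be absorbed into the left side. This gives
$$\mathfrak m_s(K_0,y]\le\frac\Omega{K_0}\,\mathfrak m_s[0,y)^3.$$
So $\mathfrak m_s[0,y)\le2N$ implies $\mathfrak m_s[0,y]\le2N$. By induction over the atoms, for each $s$ and all large $r$,
$$\chi_s^{\mathbb T}\le2\,(F(s)+1)\,V^{1/4}.\tag{8.5}$$

Applying (8.5) at $s+1$ gives $\mathfrak m_s(K,\infty)\lesssim e^{-K}$. Together with (8.4), this proves (a).

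### Step 3: a derivative bound

As in (2.6), splitting gives
$$\partial_sG_s^{\mathbb T}\le\tfrac\Omega2V^{-1/2}\,\chi_s^{\mathbb T}\,\big(G_s^{\mathbb T}*G_s^{\mathbb T}\big).$$
Let $N(s)=\max_aG_s^{\mathbb T}(a)/\Gamma(a)$. In the convolution at $a$, one of the two displacements has norm at least $|a|/2$. Hence $G_s^{\mathbb T}*G_s^{\mathbb T}\lesssim N(s)\,\chi_s^{\mathbb T}\,\Gamma$.

By (8.5) and monotonicity, $N(s)\le N(-1)+C\int_{-1}^sN$ for $s\ge-1$ in a bounded interval. By Grönwall's inequality and (8.2), $N(s)$ is bounded there. For $s<-1$ it is bounded by monotonicity. Then (8.1) gives, locally uniformly in $s$,
$$\partial_sG^{\mathbb T}_s(a)\lesssim\Delta(a).\tag{8.6}$$

### Step 4: proof of (b)

Under the hypothesis of (b), both $V^{-1/4}\langle a\rangle^{4-d}$ and $r^{2-d}$ are $o(V^{-3/4})$.

By (8.6), polymers with $|A|>K\sqrt V$ contribute at most $K^{-1}\partial_sG_s^{\mathbb T}(a)\lesssim K^{-1}V^{-3/4}$.

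Among the remaining polymers, type 3 contributes $o(V^{-3/4})$, by (8.2). Type 2 contributes $(F_K(s)+o(1))V^{-3/4}$, by Corollary 7.2.

For type 1, use the inequality $|e^{sy}\mathbf 1\{y\le K\}-e^{-y}|\le C_K\,ye^{-y}$ with $y=|A|/\sqrt V$. By (2.6), the truncated type 1 term differs from $G_{-1}^{(1)}(a)$ by at most $C_KV^{-1/4}\langle a\rangle^{4-d}$. By (8.3), it therefore equals $G_0(a)+o(V^{-3/4})$.

Letting $r\to\infty$ and then $K\to\infty$ proves (b).

### Step 5: proof of (c) and (d)

By (8.2), (8.3) and (8.6), we have $|G_s^{\mathbb T}(a)-G_0(a)|\lesssim\Delta(a)$ for all $a$.

Every sequence $a_r$ has a subsequence along which either (b) applies or $\langle a\rangle^{d-4}=O(\sqrt V)$. In the second case,
$$V^{-3/4}\le\Delta(a)=O\big(V^{-1/4}r^2\langle a\rangle^{2-d}\big)=o(G_0(a)).$$
In both cases $G_s^{\mathbb T}(a)\sim G_0(a)+V^{-3/4}F(s)$. This proves (c).

Finally, $|A|\ge\#A-1$ gives
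$$\partial_sG_s^{\mathbb T}(0)\ge V^{-1/2}\big(\chi^{\mathbb T}_s-G_s^{\mathbb T}(0)\big).$$
By (a), Step 3 and monotonicity, the right side is $\gtrsim V^{-1/4}$, locally uniformly in $s$. The matching upper bound is (8.6). Integrating from $s$ to $s'$ proves (d). ∎
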